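# The eight-vertex model and the XYZ chain: free energy, polarization and mass gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's formula for the free energy of the symmetric eight-vertex model and the Baxter–Kelland formula for its spontaneous polarization. We prove that the spin-½ XYZ chain is gapped at all non-critical couplings, with the gap predicted by Johnson, Krinsky and McCoy. The main tool is an operator-norm inversion inequality for the transfer matrix. It holds for every length and all four integrable twists, and it confines the zeros of all $2^N$ eigenvalues. The Bethe ansatz is not used.

## 1. Introduction

### 1.1 Results

Fix $0<\lambda<L\le\infty$, put $p=e^{-2L}$, and define
$$H(u)=\sinh u\prod_{n\ge1}(1-p^{2n}e^{2u})(1-p^{2n}e^{-2u}),\qquad \Theta(u)=\prod_{n\ge1}(1-p^{2n-1}e^{2u})(1-p^{2n-1}e^{-2u}).$$
Let $B_L=2e^{-L/2}H/\Theta$, and let $B_\Lambda$ be the same function with $\Lambda$ in place of $L$. In the basis $++,+-,-+,--$, Baxter's $R$-matrix is
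$$R(u)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix},\qquad
\begin{aligned}\Theta(0)\,a&=\Theta(\lambda)\Theta(u)H(\lambda-u),&\Theta(0)\,b&=\Theta(\lambda)H(u)\Theta(\lambda-u),\\ \Theta(0)\,c&=H(\lambda)\Theta(u)\Theta(\lambda-u),&\Theta(0)\,d&=4e^{-L}H(\lambda)H(u)H(\lambda-u).\end{aligned}$$
For $0<u<\lambda$ this parametrizes, up to a common factor, all weights with $a,b>0$, $d\ge0$ and $c>a+b+d$ [3, Ch. 10]. The case $L=\infty$ is the six-vertex model, and formulas are then read as limits. Set
$$\nu=\min(\lambda,L-\lambda),\qquad \theta=\frac{\lambda-\nu}2,\qquad w_*=\theta+\frac{i\pi}2,$$
$$\log\kappa(u)=\lambda-\log2-\sum_{n\ge1}\frac{\cosh n(L-2\lambda)\,\cosh n(\lambda-2u)}{n\,\sinh nL\,\cosh n\lambda},\tag{1}$$
$$\varepsilon(w)=\sum_{n\in\mathbb Z}\frac{e^{2nw}}{\cosh n\lambda},\qquad P_0=\prod_{n\ge1}\frac{\tanh^2n\lambda}{\tanh^2nL}.$$
Below, $C$ and $\gamma$ denote positive constants and $q$ a constant in $(0,1)$. They do not depend on lattice sizes, twists or inhomogeneities, and may change from line to line.

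Let $T_N(u)=\operatorname{tr}_0R_{0N}(u)\cdots R_{01}(u)$ be the transfer matrix and $Z_{M,N}=\operatorname{Tr}T_N(u)^M$ the torus partition function.

**Theorem 1 (eight-vertex model).** Let $0<u<\lambda$.

(a) *Free energy.* $(MN)^{-1}\log Z_{M,N}\to\log\kappa(u)$ as $M,N\to\infty$ through even integers.

(b) *Polarization.* Let $\sigma_0,\sigma_\ell\in\{\pm1\}$ be the arrows on two vertical edges at distance $\ell$ in one row of the $N\times N$ torus. Then
$$\limsup_{N\to\infty,\ N\text{ even}}\big|(-1)^\ell\langle\sigma_0\sigma_\ell\rangle_N-P_0^2\big|\le Cq^\ell .$$

(c) *Correlation length and interfacial tension.* Let $\Lambda_1\ge\Lambda_2\ge\cdots$ be the moduli of the eigenvalues of $T_N(\lambda/2)/\kappa(\lambda/2)^N$. Along even $N$, $\Lambda_1$ and $\Lambda_2$ are $1+O(e^{-\gamma N})$, and $\Lambda_3\to|B_\lambda(w_*)|^2<1$. Along odd $N$, $\Lambda_1\to|B_\lambda(i\pi/2)|<1$.

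Part (a) determines the free energy for all positive weights. On even tori, $Z_{M,N}$ is invariant under permutations and sign changes of $a\pm b$, $c\pm d$, and these bring generic weights into the region above [3, §§10.2, 10.11]. The remaining weights follow because $(MN)^{-1}\log Z_{M,N}$ is uniformly Lipschitz in the logarithms of the weights.

The continuously varying critical exponents that Baxter extracted from these formulas [3, §10.12] therefore hold along the whole critical line. They include $\pi/2\mu$ for the interfacial tension and $(\pi-\mu)/4\mu$ for the polarization, where $\mu=\lim\pi\lambda/L$.

Now consider the periodic XYZ chain of even length,
$$\mathcal H_N=\sum_{j=1}^N\big(J_1\sigma^x_j\sigma^x_{j+1}+J_2\sigma^y_j\sigma^y_{j+1}+J_3\sigma^z_j\sigma^z_{j+1}\big).$$
On-site rotations permute the $J_\alpha$ and change the signs of any two, so we may assume $J_3\ge J_1\ge|J_2|$. The case $J_3=J_1$ is the critical XXZ chain. The case $J_2=-J_1$ is the ferromagnetic XXZ or Ising chain, whose gap is known [19]. In all other cases define
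$$k^2=\frac{J_3^2-J_1^2}{J_3^2-J_2^2},\qquad \operatorname{cn}(v,k)=\frac{J_2}{J_3},\qquad L=\frac{\pi\mathbf K}{\mathbf K'},\qquad\lambda=\frac{\pi v}{2\mathbf K'},\qquad\mathcal J=\frac{\pi\sqrt{J_3^2-J_2^2}}{\mathbf K'}.$$
Here $\mathbf K,\mathbf K'$ are the complete elliptic integrals of modulus $k$, and $0<v<2\mathbf K$. Put $e_\infty=\frac{\mathcal J}2\,\partial_u\frac{a+c}{\kappa}\big|_{u=0}$.

**Theorem 2 (XYZ chain).** Let $E_1\le E_2\le\cdots$ be the eigenvalues of $\mathcal H_N$, with multiplicity. As $N\to\infty$ through even integers, $E_1$ and $E_2$ are $Ne_\infty+O(e^{-\gamma N})$, and
$$E_3-E_1\longrightarrow2\mathcal J\,\varepsilon(w_*)=2\mathcal J\sum_{n\in\mathbb Z}(-1)^n\frac{\cosh2n\theta}{\cosh n\lambda}>0 .$$
If $\omega_N$ is the normalized trace over the two lowest states, then $\omega_N(\sigma_0^z\sigma^z_\ell)$ satisfies the estimate of Theorem 1(b).

For example, the antiferromagnetic XXZ chain with $J_1=J_2=1$ and $J_3=\cosh\lambda$ has gap $4\sinh\lambda\sum_n(-1)^n/\cosh n\lambda$ for every $\lambda>0$. The proof also gives a particle representation of the entire spectrum; see Theorem 4 and (14).

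### 1.2 Previous work

The formulas above are classical predictions. The free energy and interfacial tension are due to Baxter [1, 2]. The gap and correlation length are due to Johnson, Krinsky and McCoy [17], and for XXZ to des Cloizeaux and Gaudin [8]. These derivations make assumptions about the location of Bethe roots and about which solutions give the leading eigenvalues. The formula for $P_0$ was conjectured by Baxter and Kelland [4]. Jimbo, Miwa and Nakayashiki [16] derived it from assumed properties of infinite corner transfer matrices.

The best rigorous results that I know of are the following.

- For the six-vertex model, the free energy and the leading eigenvalues in sectors of fixed magnetization are known [9, 10, 20]. Néel order in the XXZ chain is proved in [5]. D'Alimonte [7] recently proved the polarization formula for $a=b$, $d=0$; see also [14].
- The XYZ gap is known at the free-fermion point [22], for the XXZ ferromagnet [19], and by perturbation theory near the Ising limit.
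- For $d\ne0$, the renormalization group gives critical exponents near the free-fermion point [6, 23]. The largest eigenvalue is known on the supersymmetric manifold [11].

To my knowledge, Theorems 1 and 2 are new outside such special cases. The gap formula is new as a theorem even for the antiferromagnetic XXZ chain. Completeness of the XYZ Bethe ansatz, recently studied in [15], is not needed here. We do not treat the spontaneous magnetization of the dual Ising spins.

### 1.3 Method

Niccoli and Terras [24] characterize the twisted eight-vertex spectrum through quadratic identities, which say that $T(u)T(u+\lambda)$ is a known scalar when $u$ is an inhomogeneity. We show that these identities, together with unitarity of the fused $R$-matrix and the Schwarz lemma, make $T(u)T(u+\lambda)$ exponentially close to a scalar in a whole strip.

Inversion relations go back to Stroganov [27] and Pearce [25]. Klümper and Zittartz [18] used them, under analyticity assumptions, to describe excitations by zeros of eigenvalues. Hilbert–Schmidt versions appear in the theory of quasilocal charges [12, 13]. Fusion is due to [21], and unitary structures on the fused representations to [26]. The boundary value problem of Section 7 is a form of the difference equations of [16], which we obtain from the spectral theorem in finite volume.

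## 2. Preliminaries

### 2.1 The transfer matrix

Let $P$ be the flip, $e=|{+-}\rangle+|{-+}\rangle$, $h=H\Theta$, and $\rho(u)=h(\lambda+u)h(\lambda-u)$. The matrix $R$ is symmetric, commutes with $P$ and with each $\sigma^\alpha\otimes\sigma^\alpha$, and satisfies $R(u)^\dagger=R(\bar u)$. We use the following standard identities [3, Ch. 10], [24, §2]:
$$R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{23}(v)R_{13}(u)R_{12}(u-v),\tag{2}$$
$$R(u)R(-u)=\rho(u),\qquad R(0)=h(\lambda)P,\qquad R(\lambda-u)=\sigma_1^xR(u)^{t_1}\sigma^x_1,\tag{3}$$
$$R(u+i\pi)=-\sigma^z_1R(u)\sigma_1^z,\qquad R(u+L)=e^{2u+L-\lambda}\sigma_1^yR(u)\sigma_1^y\quad(L<\infty).\tag{4}$$

By (1), $\kappa$ is holomorphic, zero-free and $i\pi$-periodic on $-\nu<\operatorname{Re}u<\lambda+\nu$, and $\kappa(\lambda-u)=\kappa(u)$. The expansion
$$\log h(v)=v-\log2-\sum_{n\ge1}\frac{\cosh n(L-2v)}{n\sinh nL}$$
gives $\kappa(u)\kappa(-u)=\rho(u)$ for $|\operatorname{Re}u|<\nu$. Put $\mathcal R=R/\kappa$ and $\check R=P\mathcal R$. Then $\mathcal R$ is unitary on $i\mathbb R$, $\mathcal R(0)=P$, and $\mathcal R(\lambda)=|e\rangle\langle e|$.

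For $\xi_1,\dots,\xi_N\in i\mathbb R$ and a twist $K\in\{1,\sigma^x,\sigma^y,i\sigma^z\}$, define
$$\mathcal M(u)=\mathcal R_{0N}(u-\xi_N)\cdots\mathcal R_{01}(u-\xi_1),\qquad F(u)=F_N^{K,\xi}(u)=\operatorname{tr}_0K_0\mathcal M(u).$$
We write $F_N=T_N/\kappa^N$ for the case $K=1$, $\xi=0$. Each twist satisfies $(K\otimes K)e=e$ and $\sigma^xK^t\sigma^x=K^\dagger$.

The matrix $\mathcal M(u)$ is unitary on $i\mathbb R$, and (3) gives $\mathcal M(\lambda-\bar u)=\sigma^x_0(\mathcal M(u)^\dagger)^{t_0}\sigma^x_0$. So its four operator entries have norm at most $1$ on the lines $\operatorname{Re}u=0,\lambda$. These norms are $i\pi$-periodic, and the maximum principle gives
$$\|\mathcal M(u)_{ij}\|\le1\qquad(0\le\operatorname{Re}u\le\lambda).\tag{5}$$

The $F(u)$ commute by (2). Moreover $F(u)^\dagger=F(\lambda-\bar u)$ and $F(u+i\pi)=\pm F(u)$. Hence there is an orthonormal basis of joint eigenvectors. An *eigenvalue* means one of the resulting $2^N$ functions $f$. Each satisfies $\overline{f(u)}=f(\lambda-\bar u)$.

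Computing a torus partition function by rows and by columns gives, for any $2\times2$ matrices $K_j$,
$$\operatorname{Tr}\Big[(K_1\otimes\cdots\otimes K_N)\prod_{i=1}^MF_N(u-\xi_i)\Big]=\operatorname{Tr}\big[F_M^{K_N,\xi}(u)\cdots F_M^{K_1,\xi}(u)\big].\tag{6}$$

### 2.2 Elliptic functions

We have $B_\Lambda(u)=-i\sqrt k\operatorname{sn}(2i\mathbf Ku/\pi,k)$, where now $k$ has nome $e^{-2\Lambda}$. This function is odd and real on $\mathbb R$. It satisfies $B_\Lambda(u+i\pi)=-B_\Lambda(u)$ and $B_\Lambda(u)B_\Lambda(\Lambda-u)=1$.

On the cylinder $\{|\operatorname{Re}u|\le\Lambda/2\}/i\pi\mathbb Z$, it has modulus $1$ on the boundary and a single simple zero at $0$. Thus $-\log|B_\Lambda|$ is the Green function with pole at $0$. The addition formula gives
$$|B_\Lambda(t+ix)|^2=\frac{B_\Lambda(t)^2+|B_\Lambda(ix)|^2}{1+B_\Lambda(t)^2|B_\Lambda(ix)|^2}.\tag{7}$$
This is even in $t$ and in $x$, and strictly increasing in each of $t\in[0,\Lambda/2)$ and $x\in[0,\pi/2]$.

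The number $\beta_\Lambda=|B_\Lambda(i\pi/2)|=\sqrt k<1$ decreases with $\Lambda$. By the three-lines theorem,
$$|B_\Lambda(u)|\le\beta_\Lambda^{\,1-2|\operatorname{Re}u|/\Lambda}\qquad(|\operatorname{Re}u|\le\Lambda/2).\tag{8}$$
The product formula gives
$$\log B_\lambda(u)=u-\frac\lambda2+\sum_{n\ge1}\frac{\sinh n(2u-\lambda)}{n\cosh n\lambda}\qquad(0<\operatorname{Re}u<\lambda).\tag{9}$$

The function $\varepsilon$ is holomorphic on $|\operatorname{Re}w|<\lambda/2$, and $\varepsilon(ix)=\frac{2\mathbf K}\pi\operatorname{dn}\frac{2\mathbf Kx}{\pi}$ with nome $e^{-\lambda}$. For real $x$ and $|v|<\mathbf K'$,
$$\operatorname{Re}\operatorname{dn}(x+iv,k)=\frac{\operatorname{dn}(x,k)\operatorname{cn}(v,k')\operatorname{dn}(v,k')}{1-\operatorname{dn}^2(x,k)\operatorname{sn}^2(v,k')}.$$
This is minimal at $x=\mathbf K$. There it equals $k'\operatorname{cd}(v,k')$, which is positive and decreasing in $|v|$. Therefore
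$$\operatorname{Re}\varepsilon(w)\ge\varepsilon(t+i\pi/2)>0\qquad(|\operatorname{Re}w|\le t<\lambda/2).\tag{10}$$

## 3. The inversion inequality

**Theorem 3.** For all $N$, $K$ and $\xi$ as above, and $|\operatorname{Re}u|\le\nu/2$,
$$\|F(u)F(u+\lambda)-1\|\le3\prod_{j=1}^N|B_\nu(u-\xi_j)|.$$

*Proof.* By continuity in $L$ we may assume $\lambda\neq L/2$. The function $Y(u)=F(u)F(u+\lambda)-1$ is holomorphic and $i\pi$-periodic on $|\operatorname{Re}u|<\nu$, and $Y(u)^\dagger=Y(-\bar u)$.

*Step 1: fusion.* Put $A_j(u)=\mathcal R_{0j}(u)\mathcal R_{0'j}(u+\lambda)$. Then
$$F(u)F(u+\lambda)=\operatorname{tr}_{00'}(K\otimes K)A_N(u-\xi_N)\cdots A_1(u-\xi_1).$$
For every matrix $X$ we have $(1\otimes\sigma^xX^t\sigma^x)e=(X\otimes1)e$. By (3), $\mathcal R_{0'j}(u+\lambda)$ therefore acts on $e\otimes\mathbb C^2$ as $\mathcal R_{0j}(-u)$. So $A_j(u)$ is the identity on this subspace.

Let hats denote the maps induced when the auxiliary space is replaced by the three-dimensional quotient $\mathcal V=\mathbb C^4/\mathbb Ce$. The line $\mathbb Ce$ contributes $1$ to the trace, so
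$$Y(u)=\operatorname{tr}_{\mathcal V}\widehat{K\otimes K}\;\hat A_N(u-\xi_N)\cdots\hat A_1(u-\xi_1).\tag{11}$$
The image of $A_j(0)=P_{0j}\,|e\rangle\langle e|_{0'j}$ lies in $e_{00'}\otimes\mathbb C^2$. Hence $\hat A_j$ vanishes at $0$, and by (4) on all of $i\pi\mathbb Z$. It follows that $Y(u)/\prod_jB_\nu(u-\xi_j)$ is holomorphic on $|\operatorname{Re}u|\le\nu/2$.

*Step 2: an invariant Hermitian form.* Let $\delta$ be real and $\operatorname{Re}u=-\delta/2$, so that $u+\delta=-\bar u$. Put $X=R_{0j}(u)R_{0'j}(u+\delta)$ and $G_\delta=P_{00'}R_{00'}(-\delta)$. By (2),
$$G_\delta X=R_{0j}(-\bar u)R_{0'j}(u)G_\delta .$$
Since $X^\dagger=R_{0'j}(-u)R_{0j}(\bar u)$, (3) yields
$$X^\dagger G_\delta X=|\rho(u)|^2G_\delta .$$
The matrix $G_\delta$ has eigenvalues $a\pm d$ on $|{++}\rangle\pm|{--}\rangle$ and $c\pm b$ on $|{+-}\rangle\pm|{-+}\rangle$, with the weights evaluated at $-\delta$.

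If $\lambda<L/2$, take $\delta=\lambda=\nu$. Then $a>0$, $d/a=-B_L(\lambda)^2\in(-1,0]$, and $c=-b>0$. So $G=G_\delta$ is positive semidefinite with kernel $\mathbb Ce$. In this case $A_j(u)=X/\rho(u)$.

If $\lambda>L/2$, take $\delta=\lambda-L=-\nu$. Then $a,c>0$, $d/a=B_L(\lambda)B_L(\nu)=1$, and $b/c=B_L(\nu)^2\in(0,1)$. So $G=\sigma^y_{0'}G_\delta\sigma^y_{0'}$ is positive semidefinite with kernel $\mathbb Ce$. By (4), $A_j(u)=e^{2u-\nu}\sigma^y_{0'}X\sigma_{0'}^y/\rho(u)$, and $|e^{2u-\nu}|=1$.

In both cases $A_j(u)^\dagger GA_j(u)=G$, and the unitary $K\otimes K$ commutes with $G$.

*Step 3: the maximum principle.* Give $\mathcal V$ the inner product induced by $G$. On the line $\operatorname{Re}u=-\delta/2$, (11) is the partial trace of a unitary over a three-dimensional space. So $\|Y(u)\|\le3$ there. Taking adjoints gives the same bound on $\operatorname{Re}u=\delta/2$. Since $|B_\nu|=1$ on both lines, the maximum principle applied to $Y/\prod_jB_\nu(\cdot-\xi_j)$ proves the theorem. ∎

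## 4. The zeros of all eigenvalues

Put $\beta=\beta_\nu$, $N_0=\log3/\log(1/\beta)$, and $\theta_N=\theta+\nu N_0/(2N)$. Let $\mathcal C=\{0\le\operatorname{Re}u\le\lambda\}/i\pi\mathbb Z$, and let $g(u,v)\sim-\log|u-v|$ be its Dirichlet Green function.

**Theorem 4.** Let $N>N_0$. For an eigenvalue $f$, let $u_k=\lambda/2+w_k$, $1\le k\le n$, be its zeros in $\mathcal C$, with multiplicity.

(a) The multiset $\{w_k\}$ is invariant under $w\mapsto-\bar w$, and $|\operatorname{Re}w_k|\le\theta_N<\lambda/2$.

(b) Uniformly in $f$ and $u\in\mathcal C$,
$$|f(u)|=(1+O(\beta^N))\exp\Big(-\sum_kg(u,u_k)\Big).$$

(c) For $K\in\{1,i\sigma^z\}$, $N-n$ is even. For $K\in\{\sigma^x,\sigma^y\}$, it is odd. For each $n$ of the allowed parity, exactly $2\binom Nn$ eigenvalues have $n$ zeros.

*Proof.* Write $y(u)=f(u)f(u+\lambda)-1$. Theorem 3 and (8) give
$$|y(u)|\le3\beta^{N(1-2|\operatorname{Re}u|/\nu)}\qquad(|\operatorname{Re}u|\le\nu/2).\tag{12}$$
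A zero of $f$ with $0\le\operatorname{Re}u\le\nu/2$ has $y(u)=-1$. Hence $\operatorname{Re}u\ge\frac\nu2(1-N_0/N)$. The symmetry $\overline{f(u)}=f(\lambda-\bar u)$ now gives (a).

The function $\phi=\log|f|+\sum_kg(\cdot,u_k)$ is harmonic in $\mathcal C$. On both boundary circles it equals
$$\psi(x)=\log|f(ix)|=\tfrac12\log(1+y(ix))=O(\beta^N).$$
This gives (b).

For (c), consider the operator
$$\mathcal N=-\frac1\pi\int_0^\pi F(ix)^{-1}F'(ix)\,dx .$$
Since $f(\lambda+ix)=\overline{f(ix)}$, the argument principle shows that $\mathcal N$ acts on each joint eigenvector as its number of zeros. So $\mathcal N$ is Hermitian with integer spectrum.

Replace $(\lambda,L)$ by $(t\lambda,tL)$ with $t\ge1$. The condition $N>N_0$ persists because $\beta$ decreases. Thus $\mathcal N$ is continuous in $t$ and its multiplicities are constant. As $t\to\infty$, the defining formulas give
$$\check R(u)\to\operatorname{diag}(e^{-u},1,1,e^{-u})$$
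locally uniformly. In this limit $F(u)=F(0)e^{-u\mathcal D}$ with $F(0)$ unitary, so $\mathcal N\to\mathcal D$.

Here $\mathcal D$ is diagonal and counts the $j\in\{1,\dots,N\}$ with $s_{j-1}=s_j$ in a spin configuration $s$. The convention is $s_0=s_N$ for diagonal $K$ and $s_0=-s_N$ otherwise. Counting configurations gives (c). ∎

By (a) and (b), for each fixed $u\in(0,\lambda)$ there is $q<1$ such that $|f(u)|\le q^n$ whenever $n\ge1$ and $N$ is large. On the centre line, (b) and (7) give
$$|f(\lambda/2+ix)|=(1+O(\beta^N))\prod_k|B_\lambda(w_k-ix)|,\qquad|B_\lambda(w_k-ix)|\le\zeta_N,\tag{13}$$
where $\zeta_N=|B_\lambda(\theta_N+i\pi/2)|$ tends to $\zeta=|B_\lambda(w_*)|<1$.

For $K=1$ and $\xi=0$, the operator $U=F_N(0)$ is the translation $j\mapsto j+1$. The operators $\Gamma_\alpha=(\sigma^\alpha)^{\otimes N}$ commute with $F_N$.

**Lemma 5.** Let $K=1$, $\xi=0$ and $N>N_0$.

(a) If $N$ is even, the two zero-free eigenvalues $f_\pm$ have real unit eigenvectors $\Omega_\pm$ with $U\Omega_\pm=\pm\Omega_\pm$ and $i^N\Gamma_z\Omega_\pm=\Omega_\pm$. Moreover $\pm f_\pm>0$ on $[0,\lambda]$.

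(b) If $N$ is odd, some eigenvalue has $\lambda/2+i\pi/2$ as its only zero in $\mathcal C$.

*Proof.* The operators $U$ and $\Gamma_z$ do not change during the deformation above. So the joint multiplicities of $(\mathcal N,U,\Gamma_z)$ equal those of $(\mathcal D,U,\Gamma_z)$.

Complex conjugation of an eigenvector replaces $f(u)$ by $\overline{f(\bar u)}$ and preserves the number of zeros. Hence a one-dimensional joint eigenspace with $U=\pm1$ is spanned by a real vector, and its eigenvalue is real on $[0,\lambda]$.

For even $N$, $\ker\mathcal D$ is spanned by the two alternating configurations. This gives (a), since $f_\pm(0)=\pm1$.

For odd $N$, the $2N$ configurations with $\mathcal D=1$ form two translation orbits with opposite $\Gamma_z$. So the space $\mathcal N=U=\Gamma_z=1$ is one-dimensional. The single zero of its eigenvalue is fixed by $u\mapsto\bar u$ and by $u\mapsto\lambda-\bar u$. It is therefore $\lambda/2$ or $\lambda/2+i\pi/2$. Since $f(0)=f(\lambda)=1$, a single simple zero in $(0,\lambda)$ is impossible. ∎

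## 5. The free energy and the lower bound on the gap

**Proof of Theorem 1(a).** By (6) we may assume $M\ge N$. By Theorem 4 and Lemma 5,
$$\kappa(u)^{-MN}Z_{M,N}=f_+(u)^M+f_-(u)^M+O\big((1+q^M)^N-1\big)=2e^{O(M\beta^N)}+O(Nq^M).$$
The logarithm of the right side is $o(MN)$. ∎

**Proof of Theorem 1(c), apart from the lower bound on $\Lambda_3$.** For even $N$, (13) gives $\Lambda_1,\Lambda_2=1+O(\beta^N)$ and $\limsup\Lambda_3\le\zeta^2$. For odd $N$, every eigenvalue has an odd number of zeros, so one of them lies on the centre line. Hence $\limsup\Lambda_1\le\beta_\lambda$. Lemma 5(b) shows that $\Lambda_1\to\beta_\lambda$. ∎

**The energies.** We have $F_N(0)^{-1}F_N'(0)=\sum_j\check R'_{j,j+1}(0)$. With $s=B_L(\lambda)$,
$$-\check R'(0)=\text{const}+\frac{B_L'(\lambda)\,\sigma^z\otimes\sigma^z-B_L'(0)(1+s^2)\,\sigma^x\otimes\sigma^x-B_L'(0)(1-s^2)\,\sigma^y\otimes\sigma^y}{2s}.$$
By Landen's transformation, the three coefficients are $J_3/\mathcal J$, $-J_1/\mathcal J$ and $-J_2/\mathcal J$. This is the classical relation between the two models [3, §10.14]. Conjugate $\mathcal H_N$ by $\sigma^z$ on the even sites, which fixes every $\sigma_j^z$. It becomes
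$$Ne_\infty-\mathcal JF_N(0)^{-1}F_N'(0).$$

We claim that the energy attached to $f$ is, uniformly over all $2^N$ eigenvalues,
$$E=Ne_\infty+\mathcal J\sum_{k=1}^n\operatorname{Re}\varepsilon(w_k)+O(\beta^{N/2}).\tag{14}$$
Since $f'(0)/f(0)$ is real, it equals the inward normal derivative at $0$ of $\log|f|=\phi-\sum_kg(\cdot,u_k)$.

By (12), $\psi$ extends holomorphically to $|\operatorname{Im}x|\le\nu/4$ for large $N$, with bound $O(\beta^{N/2})$. So its Fourier coefficients satisfy $\psi_m=O(\beta^{N/2}e^{-|m|\nu/2})$. Therefore
$$\phi(t+ix)=\sum_m\psi_me^{2imx}\,\frac{\cosh m(\lambda-2t)}{\cosh m\lambda}$$
has gradient $O(\beta^{N/2})$ up to the boundary.

Separation of variables shows that the normal derivative at $0$ of $g(\cdot,\lambda/2+t+ix)$ is
$$2\sum_{m\in\mathbb Z}e^{2imx}\,\frac{\sinh m(\lambda-2t)}{\sinh2m\lambda},$$
with the term $m=0$ read as a limit. Its even part in $t$ is $\operatorname{Re}\varepsilon(t+ix)$. The odd parts cancel in the sum over zeros, by Theorem 4(a). This proves (14).

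By (10), (14) and Theorem 4(c), $\Omega_\pm$ are the two lowest states for large $N$, their energies are $Ne_\infty+O(\beta^{N/2})$, and
$$\liminf\,(E_3-E_1)\ge2\mathcal J\varepsilon(w_*)>0 .$$

## 6. The bounds are attained

For even $N$, let $\varphi_N$ be the maximum of $|f(\lambda/2)|$ over the eigenvalues of $F_N$ with exactly two zeros.

**Proposition 6.** $\liminf\varphi_N\ge\zeta^2$.

This completes Theorem 1(c). It also completes the gap formula of Theorem 2. Indeed, by (13) and the strict monotonicity in (7), both $w_1$ and $w_2$ for a maximizing eigenvalue must approach the set $\{\pm\theta+i\pi/2\}$. By (14), its excitation energy then tends to $2\mathcal J\varepsilon(w_*)$.

We prove the proposition by using (6) to compare with a chain of length about $\sqrt N$. Errors $O(e^{-\gamma N})$ will be negligible against all main terms.

### 6.1 The case $\theta=0$

Here $\zeta=\beta$. Take $M\sim\sqrt N$ even, and for $N/3\le N'\le N+1$ put
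$$z(N')=\operatorname{Tr}F_{N'}(\lambda/2)^M=\operatorname{Tr}F_M(\lambda/2)^{N'}.$$
Write the two leading eigenvalues of $F_M(\lambda/2)$ as $e^{\alpha+\delta}$ and $-e^{\alpha-\delta}$. Then $\alpha,\delta=O(\beta^M)$, so $N\alpha$ and $N\delta$ tend to $0$. The other eigenvalues contribute at most $2^Mq^{N'}$. Hence
$$z(N')=O(e^{-\gamma N})+2e^{N'\alpha}\times\begin{cases}\cosh N'\delta,&N'\text{ even},\\ \sinh N'\delta,&N'\text{ odd}.\end{cases}$$

All eigenvalues of $F_{N'}(\lambda/2)^M$ are nonnegative. Lemma 5(b) gives $z(N+1)\ge\beta^M/2$, and so $N\delta\ge\beta^M/5$ for large $N$.

For an even $N'\in[N/3,N/2]$, the zero-free eigenvalues give $z(N')\ge2-O(e^{-\gamma N})$. Since $\log\cosh x\le x^2/2$, this implies
$$N\alpha\ge-N^2\delta^2/4-O(e^{-\gamma N}).$$
Combining the two estimates, $z(N)-2\ge\gamma\beta^{2M}$.

On the other hand, Theorem 4(c) and (13) give
$$z(N)-2\le N^2\varphi_N^M+O(N^4\zeta_N^{4M})+O(e^{-\gamma N}).$$
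Both errors are $o(\beta^{2M})$. Taking $M$-th roots proves the claim.

### 6.2 The case $\theta>0$

Now $\nu=L-\lambda<\lambda$. Choose even integers $Q\sim N^{1/2}$ and $m\sim N^{1/4}$, and put $M=Q+m$. Consider the chain of length $M$ with twist $K=i\sigma^z$. Give $Q$ of its sites the inhomogeneities $i\pi j/Q$, $0\le j<Q$, and the other $m$ sites the inhomogeneity $0$.

Let $f$ be either of its two zero-free eigenvalues. We first show that
$$\log|f(\lambda/2)|\le-\gamma\Delta,\qquad\text{where }\Delta=e^{-Q\nu}\zeta^{2m}/m.\tag{15}$$

*Step 1: asymptotics of $y$.* Fix $t_0$ with $\nu/2<t_0<\min(\nu,\lambda/2)$, and let $\operatorname{Re}u=t_0$. By (4) and $\sigma^yK\sigma^y=-K$,
$$f(u+\lambda)=-f(u-\nu)\prod_jD(u-\xi_j),\qquad D(u)=e^{2u-\nu}\frac{\kappa(u-\nu)}{\kappa(u+\lambda)}.$$
From (1) and (9),
$$\log D(u)=2u-\nu+2\sum_{n\ge1}\frac{\cosh2n\theta\,\sinh n(2u-\nu)}{n\cosh n\lambda},\qquad D(u)=B_\lambda(u)B_\lambda(u+2\theta).$$
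Summing this series over the equally spaced inhomogeneities leaves only the terms with $Q\mid n$. As $Q$ is even,
$$\prod_{j=0}^{Q-1}D(u-i\pi j/Q)=-e^{Q(2u-\nu)}\big(1+O(e^{-\gamma Q})\big).$$

Next,
$$f(u)f(u-\nu)=\big(1+y(u-\nu)\big)\frac{f(u)}{f(u+\lambda-\nu)}=1+O(e^{-\gamma Q}).$$
The first factor is controlled by (12). For the second, $\log|f|=O(\beta^M)$ is harmonic in $\mathcal C$, so $f'/f=O(\beta^M)$ on compact subsets of the interior.

Thus $1+y(u)=e^{Q(2u-\nu)}D(u)^m(1+O(e^{-\gamma Q}))$. Since $m=o(Q)$ and $2t_0>\nu$,
$$\frac{y(u)}{1-e^{2Qu}}=-e^{-Q\nu}\big(D(u)^m+O(e^{-\gamma Q})\big)\qquad(\operatorname{Re}u=t_0).\tag{16}$$

*Step 2: a contour shift.* On $i\mathbb R$, $y$ is real, $\varepsilon$ is positive, and $\operatorname{Re}(1-e^{2Qu})^{-1}=\frac12$. The Poisson formula and $\log(1+y)\le y$ give
$$\log|f(\lambda/2)|=\frac1{2\pi}\int_0^\pi\varepsilon(ix)\log(1+y(ix))\,dx\le\frac1\pi\operatorname{Re}\int_0^\pi\frac{\varepsilon(ix)\,y(ix)}{1-e^{2iQx}}\,dx .$$
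By Theorem 3, $y$ vanishes at every zero of the denominator. So we may move the contour to $\operatorname{Re}u=t_0$ and insert (16).

In the main term, move the contour again, to $\operatorname{Re}u=-\theta$. No pole of $\varepsilon$ or $D$ is crossed, and $D(-\theta+ix)=-|B_\lambda(\theta+ix)|^2$. We obtain
$$\log|f(\lambda/2)|\le-\frac{e^{-Q\nu}}{\pi}\Big(\int_0^\pi\operatorname{Re}\varepsilon(-\theta+ix)\,|B_\lambda(\theta+ix)|^{2m}\,dx+O(e^{-\gamma Q})\Big).$$
The integrand is positive by (10), and the interval $|x-\pi/2|\le1/m$ contributes at least $\gamma\zeta^{2m}/m$. This proves (15).

*Step 3: back to the long chain.* By (6) and (15),
$$\operatorname{Tr}\Big[i^N\Gamma_z\,F_N(\lambda/2)^m\prod_{j=0}^{Q-1}F_N(\lambda/2-i\pi j/Q)\Big]=\operatorname{Tr}F_M^{K,\xi}(\lambda/2)^N\le2-\gamma\Delta,\tag{17}$$
because the eigenvalues with zeros contribute at most $2^Mq^N=o(\Delta)$ to the second trace.

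The eigenvalues $f_\pm$ of $F_N$ are real and of constant sign on the centre line. By Lemma 5(a), they contribute $2+O(e^{-\gamma N})$ to the first trace.

For the other eigenvalues we use (13) and the bound
$$\prod_{j=0}^{Q-1}|B_\lambda(w+i\pi j/Q)|=|B_{Q\lambda}(Qw)|\le Ce^{Q(|\operatorname{Re}w|-\lambda/2)}\le Ce^{-Q\nu/2}\qquad(|\operatorname{Re}w|\le\theta_N).$$
The equality holds because both sides have the same zeros and boundary values. The first inequality follows from the product formula, and the second from $Q/N\to0$. So (17) implies
$$\gamma\Delta\le CN^2e^{-Q\nu}\varphi_N^m+O(N^4e^{-2Q\nu})+O(e^{-\gamma N}).$$
Both errors are $o(\Delta)$. Hence $\varphi_N^m\ge\gamma\zeta^{2m}/(mN^2)$, and taking $m$-th roots finishes the proof. ∎

## 7. The Baxter–Kelland formula

Let $N$ be even and label the sites $0,\dots,N-1$. Fix $\tau=\pm1$ and let $\Omega=\Omega_\tau$. For $\ell<N$ define
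$$S_\ell(u)=\check R_{\ell-1,\ell}(u)\cdots\check R_{12}(u)\check R_{01}(u),\qquad s_{\ell,N}(u)=\langle\Omega,S_\ell(u)\Omega\rangle .$$
Equivalently, $S_\ell(u)=\mathcal M_\ell(0)^{-1}\mathcal M_\ell(u)$, where $\mathcal M_\ell=\mathcal R_{0\ell}\cdots\mathcal R_{01}$ uses site $0$ as its auxiliary space. By (4), $S_\ell$ is $2\pi i$-periodic, and
$$S_\ell(0)=1,\qquad S_\ell(i\pi)=(-1)^\ell\sigma_0^z\sigma_\ell^z .\tag{18}$$

**Step 1: a uniform bound.** *The functions $s_{\ell,N}$ are bounded, uniformly in $\ell$ and large $N$, on the strip $0\le\operatorname{Re}u\le\lambda$ and on fixed small discs about $0$ and $i\pi$.*

On the strip this follows from (5). Let $u$ lie in one of the discs, with $\operatorname{Re}u<0$. It suffices to bound $\|\mathcal M_\ell(u)_{ij}\Omega\|$.

Write $\Omega=F_N(u+\lambda)\Omega/f_\tau(u+\lambda)$, where $|f_\tau(u+\lambda)|\ge\frac12$ by Theorem 4(b). Decompose
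$$F_N(u+\lambda)=\sum_{k,l}\mathcal M_\ell(u+\lambda)_{kl}\,\widetilde{\mathcal M}(u+\lambda)_{lk},$$
where $\widetilde{\mathcal M}$ is the monodromy matrix of the sites outside $\{1,\dots,\ell\}$. Its entries are bounded by (5).

The products $\mathcal M_\ell(u)_{ij}\mathcal M_\ell(u+\lambda)_{kl}$ are the entries of $A_\ell(u)\cdots A_1(u)$. With respect to $\mathbb Ce\oplus e^\perp$, each $A_j$ is block triangular with diagonal blocks $1$ and $\hat A_j$. Since $\hat A_j$ vanishes at $0$ and $i\pi$, we have $\|\hat A_j\|\le\frac12$ on small discs. A geometric series then bounds the product independently of $\ell$.

Now take any sequence of even $N\to\infty$ along which the expectations of all local operators in $\Omega$ converge. Put $s_\ell=\lim s_{\ell,N}$.

**Step 2: the two boundary lines.** Let $r=(b+c)/\kappa$, so that $\check R(v)e=r(v)e$.

*For $\operatorname{Re}u=0$, the Cesàro means in $\ell$ of $s_\ell(u)$ converge to a real number. For $\operatorname{Re}u=\lambda$, the same holds for $r(\lambda-u)s_\ell(u)$.*

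We have $S_\ell=U^\ell(U^{-1}\check R_{01})^\ell$. So for $\operatorname{Re}u=0$,
$$s_{\ell,N}(u)=\langle\Omega,V^\ell\Omega\rangle,\qquad V=\tau U^{-1}\check R_{01}(u),$$
and $V$ is unitary. By the spectral theorem, these numbers are the moments of a probability measure on the unit circle. By weak compactness, so are the $s_\ell(u)$. Their Cesàro means converge to the mass of the atom at $1$, which is real.

For $\operatorname{Re}u=\lambda$, put $v=\lambda-u\in i\mathbb R$ and work on a ring of $N+2$ sites. Let $\iota_j$ be the map that inserts the vector $e$ at sites $j,j+1$, keeping the other spins in order. The substitution $v\mapsto\lambda-v$ exchanges $a$ and $b$ and fixes $c$, $d$ and $\kappa$. A direct check on three sites therefore gives
$$\check R_{j+1,j+2}(v)\,\iota_j=\check R_{j,j+1}(u)\,\iota_{j+1},\qquad\iota_{j+1}^\dagger\iota_j=1 .$$
Applying these repeatedly,
$$\iota_{\ell+1}^\dagger S_{\ell+1}(v)\,\iota_0=r(v)\,\check R_{01}(u)\cdots\check R_{\ell-1,\ell}(u)=r(v)\,S_\ell(u)^t .$$
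Let $\chi=\iota_0\Omega$. Then $\iota_{\ell+1}\Omega=(\tau U)^{\ell+1}\chi$, where $U$ is now the translation of the larger ring. Since $\Omega$ is real,
$$r(v)\,s_{\ell,N}(u)=\langle\chi,V^{\ell+1}\chi\rangle,\qquad V=\tau U^{-1}\check R_{01}(v).$$
Again $V$ is unitary, and $\|\chi\|^2=2$, so the same argument applies.

**Step 3: the boundary value problem.** On $i\mathbb R$ the ratio $b/c$ is purely imaginary, and $c$ and $\kappa$ have periodic logarithms. So $r=(c/\kappa)(1+b/c)$ has a $2\pi i$-periodic holomorphic logarithm near $i\mathbb R$. Since $r(0)=1$ and $r(v)r(-v)=1$,
$$\log r(v)=\sum_{n\ge1}r_n\sinh nv,$$
with real, exponentially decaying coefficients $r_n$. Define
$$W(u)=\exp\sum_{n\ge1}r_n\,\frac{\cosh nu-1}{\sinh n\lambda}.$$
This function is holomorphic and zero-free near the closed strip. It is positive on $\operatorname{Re}u=0$, and $r(\lambda-u)W(u)$ is positive on $\operatorname{Re}u=\lambda$.

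Put $\Phi_n=\frac1{nW}\sum_{\ell<n}s_\ell$. By Step 1, these functions are uniformly bounded on the strip and on small discs about $0$ and $i\pi$. By Step 2, $\operatorname{Im}\Phi_n\to0$ pointwise on both boundary lines. The Poisson formula and dominated convergence give $\operatorname{Im}\Phi_n\to0$ inside the strip.

The union of the open strip and the discs is connected, so every locally uniform limit point of $(\Phi_n)$ on it is constant. The constant is $1$, because $\Phi_n(0)=1$. By Montel's theorem $\Phi_n(i\pi)\to1$. By (18), this says
$$\lim_{n\to\infty}\frac1n\sum_{\ell<n}\ \lim_N\,(-1)^\ell\langle\Omega,\sigma_0^z\sigma^z_\ell\,\Omega\rangle=W(i\pi)=\exp\Big(-2\sum_{n\text{ odd}}\frac{r_n}{\sinh n\lambda}\Big).\tag{19}$$

To find the odd coefficients, note that
$$\frac{r(v)}{r(v+i\pi)}=\frac{B_L(\lambda)+B_L(v)}{B_L(\lambda)-B_L(v)}=\prod_{j\in\mathbb Z}\frac{\tanh\frac12(\lambda+v+2jL)}{\tanh\frac12(\lambda-v+2jL)}.$$
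The last two expressions agree because both are elliptic with periods $2L$ and $2\pi i$, have the same zeros and poles, and equal $1$ at $v=0$. Expanding the logarithm gives, for odd $n$,
$$r_n=\frac{2\sinh n(L-\lambda)}{n\sinh nL}.$$
Since $\sum_{j\ge1}\log\tanh j\lambda=-\sum_{n\text{ odd}}(\coth n\lambda-1)/n$, we conclude that
$$W(i\pi)=\exp\Big(-4\sum_{n\text{ odd}}\frac{\coth n\lambda-\coth nL}{n}\Big)=P_0^2 .$$

**Step 4: removing the Cesàro mean.** Let $\Pi_\pm$ be the projections onto $\Omega_\pm$. By Theorem 4 and Lemma 5, for fixed $u\in(0,\lambda)$ and fixed $j$,
$$F_N(u)^{N-j}-\Pi_+-(-1)^j\Pi_-\to0$$
in trace norm. In particular $\langle\sigma_0\sigma_\ell\rangle_N=\omega_N(\sigma_0^z\sigma_\ell^z)+o(1)$ for every such $u$.

Put $F=F_N(\lambda/2)$ and $F^z=\operatorname{tr}_0\sigma_0^z\mathcal M(\lambda/2)$, where $0$ again denotes the auxiliary space. By (6),
$$2\,\omega_N(\sigma^z_0\sigma^z_\ell)=\operatorname{Tr}\big[F^zF^{\ell-1}F^zF^{N-\ell-1}\big]+o(1).$$
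We have $\|F^z\|\le2$ by (5), and in operator norm
$$F^{\ell-1}=\Pi_++(-1)^{\ell-1}\Pi_-+O(q^\ell)+o(1).$$
The operator $F^z$ anticommutes with $\Gamma_x$. Each $\Omega_\pm$ is an eigenvector of $\Gamma_x$, since $f_\pm$ is a simple eigenvalue. Hence $\Pi_\pm F^z\Pi_\pm=0$, and
$$(-1)^\ell\omega_N(\sigma^z_0\sigma^z_\ell)=\eta_N+O(q^\ell)+o(1),\qquad\eta_N=-\operatorname{Tr}\big[F^z\Pi_-F^z\Pi_+\big].$$

The bounded sequence $\eta_N$ does not depend on $\ell$. Every subsequence has a further subsequence along which $\eta_N$ and all local expectations in $\Omega_\pm$ converge. Along it, (19) forces $\eta_N\to P_0^2$. Thus $\eta_N\to P_0^2$ along all even $N$. This proves Theorem 1(b) and the last assertion of Theorem 2. ∎
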